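\documentclass[a4paper,10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{theorem}{Theorem}[section]
\theoremstyle{definition}
\newtheorem{remark}{Remark}
\numberwithin{equation}{section}
\allowdisplaybreaks

\begin{document}

\title{Convergence of Spherical Shocks to Guderley's Solution}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The development of a shock in spherical symmetry was established by Christodoulou and Lisibach. Their result is local and leaves open the fate of a shock which moves toward the centre. In 1942 Guderley found a self-similar collapse of an infinitely strong shock, which is expected to be the universal last stage of such a motion. Proofs have been limited to solutions which are specially prepared or which start close to it. The present work proves convergence to Guderley's solution, for a monatomic gas with positive pressure ahead of the shock, from data far from it. The data include an explicit class with shocks of every Mach number, all sufficiently weak shocks with gradients comparable to their strength, and an open set of small smooth data.
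\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}

\subsection{Overview}
Smooth solutions of the Euler equations form shocks. In spherical symmetry the continuation past the first singularity was constructed by Yin \cite{Yin} and by Christodoulou and Lisibach \cite{CL}; see \cite{Leb,BDSV,Chr} for related problems. These works follow the shock for a short time, during which it is weak. The authors of \cite{CL} name the continuation and the breakdown of the shock as questions to be studied next. For an incoming shock, breakdown takes place at the centre.

The present work follows an incoming shock from its birth to the centre. It shows that the shock becomes infinitely strong and that the flow behind it forgets its initial data, apart from scale factors. The limit is the self-similar solution of Guderley.

\subsection{Shock Convergence}
In Guderley's solution \cite{Gud} a shock of radius $R$ moves with speed proportional to $R^{-A}$ into a gas at rest at zero pressure. The exponent is selected by regularity across a sonic line. For $\gamma=5/3$ in three dimensions its numerical value is $A\approx0.4527$ \cite{Laz}. The existence of the solution was proven by Jang, Liu and Schrecker \cite{JLS}. Whitham's approximate rule \cite{Whi} and computations \cite{Pon} indicate that it attracts converging shocks of any initial strength. The rigorous determination of this basin of attraction is singled out as a central open problem in \cite{CSV}. The role of the vanishing pressure is questioned in \cite{JT}.

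Two results come closest to ours. Cialdea, Shkoller and Vicol \cite{CSV} construct special shock-free data of class $C^{1,1/3}$, with a core at zero pressure, whose solution eventually coincides with Guderley's. Cialdea \cite{Cia} proves nonlinear stability under small radial perturbations, with a small ratio of the pressure ahead to the pressure behind the shock. The smooth implosions of \cite{MRRS,ChSV} contain no shock and also start near a self-similar profile.

We prove convergence to Guderley's solution, at a rate $R^\theta$, in three situations.
\begin{enumerate}
\item The data contain a shock of arbitrary Mach number, and the derivatives behind it satisfy the explicit inequalities \eqref{region} (Theorem \ref{main}).
\item The data contain a sufficiently weak shock, followed by an arbitrary profile whose $C^1$ size is comparable to the strength of the shock (Theorem \ref{weak}).
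\item The data are smooth, isentropic and belong to a certain open set, which can be taken arbitrarily close to a state of rest with positive pressure (Theorem \ref{smooth}).
\end{enumerate}

The proof uses transport equations for derivatives along characteristics, as in Lax \cite{Lax} and John \cite{John}. We divide the two acoustic derivatives by the geometric source term. The resulting quantities stay of order one from the acoustic regime to infinite Mach number, and we find a region which they cannot leave. The region lives on the wedge $R\le r\le\frac43R$, through whose outer boundary no characteristic enters. When the shock has become strong the region shrinks. In the smaller region the difference from the self-similar solution obeys a maximum principle with decay.

We treat the non-relativistic ideal gas with $\gamma=5/3$, to which the numerical constants are adapted. All numerical inequalities can be checked by hand. The solution is constructed in a domain of determinacy which contains the shock up to the collapse. We do not treat the flow outside this domain, the reflected shock, or perturbations without symmetry.

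\section{The Monatomic Gas}

\subsection{Equations of Motion}
Let $\rho$ be the density, $p$ the pressure, $c=(5p/3\rho)^{1/2}$ the sound speed and $U$ the \emph{inward} radial velocity. The \emph{state of rest} is $U=0$, $\rho=c=1$, $p=p_0=3/5$. We set
\[
\ell=\tfrac35\log(p/p_0),\qquad S=\log c-\tfrac13\ell,\qquad \omega=\frac{2c}r,\qquad g=\frac{2U}r .
\]
Then $S$ is a multiple of the entropy and $\log\rho=\ell-2S$. Let
\[
D=\partial_t-U\partial_r,\qquad N=c\,\partial_r,\qquad D_\pm=D\pm N .
\]
The integral curves of $D_-$, $D_+$, $D$ are the incoming characteristics, the outgoing characteristics and the flow lines. The Euler equations read
\begin{equation}\label{euler}
D\ell=\partial_rU+g,\qquad DU=cN\ell,\qquad DS=0 .
\end{equation}
With $y=D_+\ell$, $x=D_-\ell$, $e=NS$ we have
\begin{equation}\label{first}
D_+U=c(y-g),\quad D_-U=c(g-x),\quad D_+\log c=\tfrac13y+e,\quad D_-\log c=\tfrac13x-e .
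\end{equation}
Applying $[D,N]=\big(\tfrac23(x+y)-g\big)N$ to $\ell$, $U$ and $S$ gives
\begin{equation}\label{second}
\begin{aligned}
D_-y&=\tfrac13y(2y+x)-g(x+y)+\tfrac32g^2+\tfrac12(\omega+e-g)(y-x),\\
D_+x&=\tfrac13x(2x+y)-g(x+y)+\tfrac32g^2+\tfrac12(\omega+e+g)(y-x),\\
De&=\big(\tfrac23(x+y)-g\big)e .
\end{aligned}
\end{equation}
As usual, these equations hold along the respective curves for $C^1$ solutions.

\subsection{Jump Conditions}
Let $r=R(t)$ be an incoming shock with speed $W=-\dot R$. The state ahead, in $r<R$, carries the index $a$. Quantities without index refer to the state behind. With $n=(W-U)/c$ the jump conditions are
\begin{equation}\label{RH}
\frac{U-U_a}{c}=\frac34\Big(\frac1n-n\Big),\qquad \frac{p_a}p=\frac{5n^2-1}4,\qquad\frac{\rho_a}\rho=\frac{4n^2}{3+n^2}.
\end{equation}
The Lax conditions amount to $n_\infty<n<1$, where $n_\infty=1/\sqrt5$ corresponds to infinite Mach number. Let $q=(1-n)/(1+n)$. For a fixed state ahead, \eqref{RH} gives
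\begin{equation}\label{hug}
\frac1c\frac{dU}{d\ell}=\frac{1+q^3}{1-q^3},\qquad \frac{dS}{d\ell}=\frac{(1-n^2)^2}{2n^2(3+n^2)} .
\end{equation}
The derivative along the shock, denoted by a dot, is $D-nN$. By \eqref{first},
\begin{equation}\label{kin}
\dot\ell+\dot U/c=ng+(1-n)y=:G,\qquad \dot\ell-\dot U/c=(1+n)x-ng,\qquad \dot S=-ne .
\end{equation}
If the state ahead is the state of rest, \eqref{hug} and \eqref{kin} yield
\begin{equation}\label{bc}
\dot\ell=\frac{1-q^3}2G,\quad \frac{\dot U}c=\frac{1+q^3}2G,\quad (1+n)x=ng-q^3G,\quad e=-\frac{(1-n)^2}{2n^2(1+n)}G .
\end{equation}

More generally, the state ahead will be a given $C^1$ solution on $r\le1$, $0\le t\le2$, at $C^1$ distance at most $\varepsilon$ from the state of rest. The jump conditions can be written as
\[
U=U_a+\frac{p-p_a}{\sqrt{\rho_a(4p+p_a)/3}},\qquad \rho=\rho_a\frac{4p+p_a}{p+4p_a}.
\]
Suppose that $p\ge p_1>p_0$ on the shock and that $\varepsilon$ is small. Differentiating these formulas shows that \eqref{bc} holds with errors $O(\varepsilon c)$, uniformly in $p$.

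\subsection{Local Existence}
Data containing a shock are called \emph{compatible} if they are $C^1$ on each side and satisfy the jump conditions, the Lax conditions and the differentiated jump conditions. The last of these prescribe $x$ and $e$ behind the shock.

We use the following result \cite{LY}. Compatible data have a unique local solution which is $C^1$ on each side of a single shock. It continues in a domain of determinacy as long as the $C^1$ norms stay bounded, $R,\rho,p$ stay away from zero, and the Lax inequalities stay uniformly strict.

\section{Setting the Scene}

\subsection{Normalized Derivatives}
Let $R(0)=1$, and let
\[
s=-\log R,\qquad \xi=r/R,\qquad \zeta=\log\xi,\qquad\delta=\xi-1 .
\]
Where $U>0$ we define
\[
\mu=\frac Uc,\quad \nu=\frac{\xi W-U}c,\quad P=1-\frac yg,\quad Q=1-\frac xg,\quad E=-\frac e\omega,\quad \Sigma=1+P+Q .
\]
On the shock $\nu=n$. The \emph{sonic line} is $\nu=1$. Multiplying $D_\pm$ and $D$ by $2/\omega$ we obtain
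\[
L_\pm=(\nu+\mu)\partial_s+(\nu\pm1)\partial_\zeta,\qquad L_0=(\nu+\mu)\partial_s+\nu\partial_\zeta .
\]
From \eqref{first},
\begin{gather}
\partial_\zeta\log U=-(P+Q),\quad\partial_\zeta\log c=\tfrac\mu3(Q-P)-2E,\quad \partial_\zeta\log\rho=\mu(Q-P)+4E,\label{space}\\
L_+\log\mu=2\big(E-P-\tfrac\mu3(1-P)\big),\qquad L_-\log\mu=2\big(Q-E-\tfrac\mu3(1-Q)\big).\label{Lmu}
\end{gather}
Together with \eqref{second} these give the system
\begin{equation}\label{sys}
\begin{aligned}
L_-P&=f:=1+Q-2PQ-\mu P\Sigma+\big(\tfrac\mu3(1-P)-E\big)(P-Q),\\
L_+Q&=h:=-1-P+2PQ-\mu Q\Sigma-\big(\tfrac\mu3(1-Q)+E\big)(P-Q),\\
L_0E&=k:=-\mu\Sigma E,\\
\partial_\zeta\mu&=m:=\mu\big(2E-(1-\tfrac\mu3)P-(1+\tfrac\mu3)Q\big),\\
\partial_\zeta\nu&=v:=\mu\Sigma+\nu\big(1+2E-\tfrac\mu3(Q-P)\big).
\end{aligned}
\end{equation}

\subsection{Boundary Values}
Let $B=1-(1-n)P$, so that $G=gB$. For $\varepsilon=0$, \eqref{RH} and \eqref{bc} give on the shock
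\begin{gather}
\mu=\frac{3(1-n^2)}{4n},\qquad Q=\frac{1+q^3B}{1+n},\qquad E=\frac{(1-n)^2}{2n^2(1+n)}\mu B,\label{bv}\\
\frac{d\log U}{ds}=\frac{(1+q^3)B}{n+\mu},\qquad\frac{d\ell}{ds}=\frac{(1-q^3)\mu B}{n+\mu}.\label{growth}
\end{gather}
For $\varepsilon>0$ and $p\ge p_1$ the error is $O(\varepsilon/c)$ in the first of these formulas and $O(\varepsilon R)$ in the others.

\subsection{Admissible Data}
The \emph{wedge} is the region $1\le\xi\le\frac43$. We consider in it the inequalities
\begin{equation}\label{region}
\begin{gathered}
\frac13<P<\bar P(\mu):=\frac5{2+5\mu},\qquad \frac12-\Big(\frac34+2\mu\Big)\delta<Q<\frac34+\frac\delta2,\\
0<E<\min\Big\{\frac35,\frac{\mu\xi^2}2\Big\},\qquad 0<\mu<\frac{27}{20}.
\end{gathered}
\end{equation}
Compatible data on $1\le r\le\frac43$ which satisfy \eqref{region} are called \emph{admissible}.

\begin{remark}
Whitham's rule amounts to setting $P=1/(1+\mu)$ on the shock. This suggested the form of $\bar P$.
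\end{remark}

\begin{remark}
There are admissible data for every $n\in(n_\infty,1)$. Take $P\equiv\frac12$, and let $Q$ be constant and equal to its value in \eqref{bv}. Let $E/\mu$ be positive and decrease rapidly from its value in \eqref{bv}. Then solve \eqref{space}. Since $m\le2\mu E$, the bounds \eqref{shockineq} below imply \eqref{region}.
\end{remark}

\section{Continuation up to the Centre}

\begin{proposition}\label{inv}
Let $p_1>p_0$, and let $\varepsilon$ be small depending on $p_1$. For admissible data with $p(0,1)\ge p_1$ the solution exists in the wedge up to a time $T<2$ at which $R\to0$. It satisfies \eqref{region}, and $d\ell/ds$ is bounded below on the shock by a positive constant depending only on $p_1$.
\end{proposition}

\begin{proof}
We consider a time interval on which \eqref{region} holds with non-strict inequalities and $p\ge p_1$ on the shock. Then $-\frac{13}{20}\le Q\le\frac{11}{12}$ and $\frac47\le\bar P<\frac52$.

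\emph{The shock.} Let first $\varepsilon=0$. We have $(1-n)/\mu=4n/(3+3n)<\frac23$ and $\mu P<1$. Hence $\frac13<B\le(2+n)/3$. Moreover $(c+U)/W=1+4n(1-n)/(3+n^2)<\frac43$. From \eqref{bv}, whose upper bounds are largest at $n=n_\infty$, we obtain
\begin{equation}\label{shockineq}
\begin{gathered}
\mu<1.342,\qquad \tfrac12<Q<0.73,\qquad 0<E<0.431\mu,\\
W>c+\tfrac13U,\qquad W>\tfrac34(c+U),\qquad d\ell/ds>0 .
\end{gathered}
\end{equation}
Since $p\ge p_1$, $n$ lies in a compact subset of $[n_\infty,1)$, on which these inequalities have uniform margins. They therefore persist for small $\varepsilon$. In particular $p\ge p_1$ is preserved, and the conditions on $Q,E,\mu$ in \eqref{region} are strict on the shock.

\emph{The outer boundary.} By \eqref{space},
\[
\partial_\zeta(c+\tfrac13U)=-\tfrac23UP-2cE<0,\qquad\partial_\zeta(c+U)=-\tfrac23U(2P+Q)-2cE<0 .
\]
So the two lower bounds for $W$ hold throughout the wedge, that is,
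\begin{equation}\label{nu}
\nu>\xi(1+\tfrac\mu3)-\mu,\qquad\nu>\tfrac34\xi(1+\mu)-\mu .
\end{equation}
In particular $\nu>1$ at $\xi=\frac43$. All characteristics leave the wedge there, so the wedge is a domain of determinacy.

It remains to exclude a first time at which one of the inequalities \eqref{region} becomes an equality. We show in each case that the derivative along the relevant characteristic points strictly into the region. This is a contradiction, because the backward characteristic lies in the wedge. For $P$ this is true also at a point of the shock, where $\nu<1$.

\emph{The bounds for $\mu$ and $E$.} Since $\Sigma>0$, the equation $L_0E=-\mu\Sigma E$ preserves $0<E<\frac35$. By \eqref{Lmu}, $\mu$ stays positive, and at $\mu=\frac{27}{20}$
\[
\tfrac12L_+\log\mu\le\tfrac35-\tfrac13\cdot\tfrac{11}{20}-\tfrac9{20}<0 .
\]
Next,
\[
L_0\log\frac E{\mu\xi^2}=P-Q-\frac\mu3\big(1+4(P+Q)\big)-2\nu\le\bar P-\frac12+\Big(\frac34+2\mu\Big)\delta+0.09\mu-2\nu .
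\]
If $\mu\le\frac35$, this is negative because $\bar P\le\frac52-\frac52\mu$ and $2\nu>2+2\delta-\frac43\mu$. If $\mu\ge\frac35$, it is negative because $\bar P\le1$ and $2\nu>\frac12(3-\mu)+\frac32(1+\mu)\delta$.

\emph{The bounds for $P$.} The function $f$ is affine in $Q$. At $P=\frac13$ it equals $\frac43-\frac{25}{27}\mu+\frac23E$ for $Q=1$ and $\frac79-E$ for $Q=-\frac23$. Both values are positive.

At $P=\bar P$ we have $\mu P=1-\frac25P$, and \eqref{Lmu}, \eqref{sys} give
\begin{align*}
P^2L_-\Big(\frac1P-\mu\Big)={}&\tfrac25P\big[\tfrac32-P+Q(2P-1)\big]+E\big[3P-\tfrac45P^2-Q\big]\\
&+\tfrac\mu3\big[(1-P)(Q-P)+2P(1-\tfrac25P)(1-Q)\big].
\end{align*}
Since $Q\ge\frac14-\frac23\mu$, the first bracket is at least $\mu(8-P)/12>0$. The second is positive for $\frac47\le P\le\frac52$. The third equals $(1-P)^2$ for $Q=1$ and $-\frac23+3P-\frac13P^2>0$ for $Q=-\frac23$, so it is non-negative. Thus $1/P-\mu$ cannot decrease to $\frac25$.

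\emph{The upper bound for $Q$.} Let $Q=\frac34+\frac\delta2$. From $P\le\frac52$, $E\le\frac89\mu$ and \eqref{nu} we get
\[
-h\ge-\tfrac14-\tfrac52\delta+\tfrac7{12}\mu,\qquad \tfrac12\xi(1+\nu)\ge1+\tfrac32\delta-\tfrac49\mu .
\]
Therefore $L_+(Q-\frac\delta2)=h-\frac12\xi(1+\nu)<0$.

\emph{The lower bound for $Q$.} Let $\lambda=\frac34+2\mu$ and $Q=\frac12-\lambda\delta$. We have to show that
\[
H:=L_+(Q+\lambda\delta)=h+\lambda\xi(1+\nu)+4\delta\mu\big(E-P-\tfrac\mu3(1-P)\big)>0 .
\]
This expression decreases with $P$, because $2\lambda\delta+\mu Q>0$. So we may put $P=\bar P$. Then $P>Q$ and $\frac13(1-P)\le\frac17$. We use $0\le E\le\frac12\mu\xi^2$, the first of \eqref{nu}, and $\xi^2\ge\frac83\xi-\frac{16}9$. This gives $H\ge\tilde H$, where
\begin{align*}
\tilde H={}&\lambda\big[\xi(1-\mu)+(\tfrac83\xi-\tfrac{16}9)(1+\tfrac\mu3)\big]-4\delta\mu P-\tfrac47\delta\mu^2-1-2\lambda\delta P\\
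&-\mu Q\Sigma-\mu\big(\tfrac13(1-Q)+\tfrac12\xi^2\big)(P-Q).
\end{align*}
For fixed $\mu$ this is concave in $\delta$, so it suffices to check the end points. At $\delta=0$, using $\mu\bar P\le\frac14+\frac58\mu$,
\[
\tilde H=\tfrac5{12}+\tfrac{17}6\mu-\tfrac{38}{27}\mu^2-\tfrac76\mu P\ge\tfrac18+\tfrac{101}{48}\mu-\tfrac{38}{27}\mu^2>0 .
\]
At $\delta=\frac13$, using $P=\frac52-\frac52\mu P$,
\begin{align*}
\tilde H&=\tfrac1{12}+\tfrac{203}{36}\mu-\tfrac{101}{36}\mu P-\big(\tfrac{32}{27}+\tfrac4{21}-\tfrac49P\big)\mu^2-\tfrac{16}{27}\mu^3\\
&\ge\tfrac1{12}+\tfrac{203}{36}\mu-\tfrac{101}{36}\mu P-2\mu^2 .
\end{align*}
Hence $(2+5\mu)\tilde H\ge\frac16-\frac73\mu+10\mu^2>0$.

Thus \eqref{region} persists. By \eqref{growth} and \eqref{space}, $U,c,\rho$ are bounded above and below, with bounded derivatives, as long as $R$ is bounded below. The solution therefore continues until $R\to0$. The shock is supersonic with respect to the state ahead, so $T<2$.
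\end{proof}

\section{Convergence}

By Proposition \ref{inv}, $p$ grows on the shock at least exponentially in $s$. By \eqref{RH}, $n-n_\infty$ decays exponentially. Hence there is $\theta_0>0$ such that at $\zeta=0$, up to errors $O(e^{-\theta_0s})$,
\begin{equation}\label{strong}
\begin{gathered}
\nu=n_\infty=0.44721\ldots,\qquad\mu=3n_\infty=1.34164\ldots,\qquad B=1-(1-n_\infty)P,\\
Q=0.69098\ldots\times(1+0.05572\ldots\times B),\qquad E=0.70820\ldots\times B,\\
\frac{d\log U}{ds}=0.59016\ldots\times B .
\end{gathered}
\end{equation}
For $\frac13\le P\le\bar P$ these formulas give $0.717<Q<0.723$ and $0.483<E<0.578$.

\subsection{Asymptotic Bounds}
From now on we restrict ourselves to $0\le\zeta\le0.18$. We write $\nu_0(\zeta)=0.44+3.15\zeta$ and note that $\nu_0(0.18)>1$.

\begin{lemma}\label{volterra}
Consider a solution of \eqref{sys} for $s\ge s_0$, $0\le\zeta\le\zeta_1\le0.18$, with $\frac13\le P\le\bar P(\mu)$ and $\mu\le1.35$. Suppose that at $\zeta=0$ we have $\nu<0.45$ and
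\begin{equation}\label{barriers}
0.71-2.1\zeta<Q<0.73,\quad\frac{0.21}{\nu_0}<E<0.58,\quad\mu>1.34-1.4\zeta,\quad\nu>\nu_0 .
\end{equation}
Then \eqref{barriers} holds for $s\ge s_0+5\zeta$. In this region also $v>3.15$ and $\nu<1.38$.
\end{lemma}

\begin{proof}
Consider a point of equality with smallest $\zeta$ in a region $s_0+5\zeta\le s\le s_1$. The backward curves of $L_+$, $L_0$ and $\partial_\zeta$ from this point lie in the region, since $(\nu+\mu)/\nu<5$. At the point we have
\[
\mu\ge1.088,\quad P<0.68,\quad\mu P<0.772,\quad Q\ge0.332,\quad E>0.208,\quad\mu\Sigma<3.11 .
\]
We exclude each case of equality.

At $Q=0.73$ we have $h<0$. On the lower barrier for $Q$, the function $-h$ increases with $P$ and $\mu$. At $P=0.68$, $\mu=1.35$ it increases with $Q$, and at $Q=0.71$ it is less than $3.01$. Hence $-h<2.1(1+\nu)$, which excludes equality.

We have $L_0E<0$, and $L_0\log(\nu_0E)\ge3.15-\mu\Sigma>0$. This excludes equality for $E$. Further,
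\[
m\ge-0.772\times0.64-1.35\,(0.73\times1.45-0.41)>-1.4 ,
\]
which excludes equality for $\mu$.

Finally, $v$ increases with $\nu$, and at $\nu=\nu_0$ it increases with $P,Q,E,\mu$. At the lower barriers, with $P=\frac13$, we have $\frac13\nu\mu(Q-P)<0.08$. Therefore
\[
v\ge(1.34-1.4\zeta)(2.043-2.1\zeta)+\nu_0+0.42-0.08>3.15 .
\]
This proves \eqref{barriers}. The bound $v\le3.11+2.3\nu$ then gives $\nu<1.38$ by integration.
\end{proof}

Let $\mathcal B$ be the box
\[
\begin{gathered}
0.38\le P\le0.52,\qquad0.33\le Q\le0.73,\qquad0.2\le E\le0.58,\\
1.08\le\mu\le1.35,\qquad\nu_0(\zeta)\le\nu\le1.38 .
\end{gathered}
\]
For $Q,E,\mu$ in these ranges and $\frac13\le P\le0.68$, the function $f$ decreases with $P$ and $\mu$ and is affine in each of $Q$, $E$. Evaluation at the corners gives
\begin{equation}\label{fsign}
f>0.05\quad\text{for }P\le0.38,\qquad f<-0.05\quad\text{for }P\ge0.52 .
\end{equation}

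\begin{lemma}\label{enter}
The solution of Proposition \ref{inv} lies in $\mathcal B$ for $0\le\zeta\le0.18$ and all large $s$.
\end{lemma}

\begin{proof}
By \eqref{strong}, Lemma \ref{volterra} applies for large $s_0$. We have $\nu<1$ at $\zeta=0$ and $\nu>1$ at $\zeta=0.18$. So backward incoming characteristics remain in the strip. Along them $dP/ds=f/(\nu+\mu)$. By \eqref{fsign}, $P$ reaches $[0.38,0.52]$ within a bounded interval of $s$ and stays there.
\end{proof}

We shall need the partial derivatives of the right hand sides of \eqref{sys}. Those of $f$ and $h$ are
\begin{align*}
f_P&=-2Q-\tfrac23\mu(1+Q+4P)-E,& h_P&=-1+2Q-\tfrac\mu3(1+2Q)-E,\\
f_Q&=1-2P-\tfrac\mu3(1+2P)+E,& h_Q&=2P+E-\tfrac23\mu(1+P+4Q),\\
f_\mu&=-P\Sigma+\tfrac13(1-P)(P-Q),& h_\mu&=-Q\Sigma-\tfrac13(1-Q)(P-Q),
\end{align*}
and $f_E=h_E=Q-P$. On $\mathcal B$ we have the bounds in the following table. A diagonal entry is an upper bound for the derivative itself. The other entries bound absolute values.
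\begin{equation}\label{table}
\begin{array}{c|ccccc}
&\partial_P&\partial_Q&\partial_E&\partial_\mu&\partial_\nu\\\hline
f&-2.9&0.76&0.35&1.25&0\\
h&1.67&0&0.35&1.65&0\\
k&0.79&0.79&-1.84&1.31&0\\
m&0.75&1.96&2.7&0.5&0\\
v&1.98&1.16&2.76&2.25&2.25
\end{array}
\end{equation}
Moreover $|h|\le2.92$, $|k|\le1.77$ and $|m|\le1.28$ on $\mathcal B$.

\subsection{The Self-Similar Solution}
A \emph{Guderley solution} is a solution of the form
\[
W=R^{-A},\qquad (U,c,\rho)=\big(W\hat U(\xi),W\hat c(\xi),\hat\rho(\xi)\big),
\]
with $U_a=p_a=0$, $\rho_a=1$, which is analytic across the sonic line. For such a solution $P,Q,E,\mu,\nu$ depend only on $\zeta$, and \eqref{strong} holds without errors. We construct it here because we need bounds for it.

\begin{proposition}\label{gud}
There is a Guderley solution on $0\le\zeta\le0.18$, with $0.42<A<0.47$, whose normalized variables $(P_*,Q_*,E_*,\mu_*,\nu_*)$ lie in $\mathcal B$. They satisfy
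\begin{equation}\label{slopes}
|P_*'|\le0.76,\qquad|Q_*'|\le2.03,\qquad|E_*'|\le1.77/\nu_0 .
\end{equation}
\end{proposition}

\begin{proof}
For given $A$ the ansatz reduces \eqref{euler} to ordinary differential equations which are regular for $0<\nu<1$. By the last formula of \eqref{strong} we may use $P(0)\in[0.38,0.52]$ as the parameter instead of $A$. This gives the stated range of $A$. As long as $P\in[0.38,0.52]$, Lemma \ref{volterra} applies. Indeed, \eqref{Lmu} shows as in Proposition \ref{inv} that $\mu$ cannot reach $1.35$.

For $\nu<1$, \eqref{fsign} shows that $P'=f/(\nu-1)$ is positive at $P=0.52$ and negative at $P=0.38$. Consider the parameters for which $P$ leaves the interval upward, respectively downward, before $\nu=1$. They form two disjoint, relatively open, non-empty sets. So for some parameter $P$ stays in the interval until $\nu\to1$, which happens at some $\zeta_0<0.18$.

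Introduce $\sigma$ by $d\zeta/d\sigma=\nu-1$. The solution is an orbit of the analytic vector field
\[
\Big(f,\ \frac{\nu-1}{\nu+1}h,\ \frac{\nu-1}{\nu}k,\ (\nu-1)m,\ (\nu-1)v\Big).
\]
As $\sigma\to-\infty$ the variables $Q,E,\mu,\nu$ converge. Since $P$ is bounded and $f_P\le-2.9$, $P$ converges to the zero of $f$. The limit lies on the three-dimensional manifold of equilibria $\{\nu=1,\ f=0\}$, which has the transversal eigenvalues $f_P<0$ and $v>0$. By normal hyperbolicity \cite{Fen} the orbit lies on the unstable curve of its limit point. This curve is analytic and transversal to $\nu=1$.

The solution therefore continues analytically across $\zeta_0$, and by analyticity it still solves \eqref{euler}. For $\nu>1$, \eqref{fsign} keeps $P$ in $[0.38,0.52]$. So the solution extends to $\zeta=0.18$ and lies in $\mathcal B$.

The bounds for $Q_*'=h/(1+\nu_*)$ and $E_*'=k/\nu_*$ follow. Differentiating the equation for $P_*$ we get
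\[
(\nu_*-1)P_*''+(v-f_P)P_*'=f_QQ_*'+f_EE_*'+f_\mu\mu_*' .
\]
The right hand side is bounded by $0.76\times2.03+0.35\times4.03+1.25\times1.28<4.56$. At a maximum of $|P_*'|$ we have $(\nu_*-1)P_*'P_*''\ge0$. This includes the end points, because $\nu_*(0)<1<\nu_*(0.18)$. Since $v-f_P\ge6.05$, we obtain $|P_*'|\le0.76$.
\end{proof}

\subsection{Estimates for the Differences}
Let $\Delta P=P-P_*$, and similarly for the other variables and for $f,h,k,m,v$. With the operators of the time-dependent solution we have
\begin{equation}\label{diff}
\begin{gathered}
L_-\Delta P=\Delta f-P_*'\Delta\nu,\qquad L_+\Delta Q=\Delta h-Q_*'\Delta\nu,\qquad L_0\Delta E=\Delta k-E_*'\Delta\nu,\\
\partial_\zeta\Delta\mu=\Delta m,\qquad\partial_\zeta\Delta\nu=\Delta v .
\end{gathered}
\end{equation}
We introduce the weights $w_P=1$ and
\begin{align*}
w_Q&=0.03+1.3\zeta+6\zeta^2,& w_E&=0.4+3\zeta,\\
w_\mu&=0.01+2\zeta+8\zeta^2,& w_\nu&=0.01+3.3\zeta+18\zeta^2 .
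\end{align*}
On $[0,0.18]$ they are bounded by $0.46$, $0.94$, $0.63$, $1.19$ respectively, and $w_\nu/\nu_0\le0.1+6.5\zeta$. They satisfy
\begin{equation}\label{weights}
\begin{aligned}
2.9&>0.76w_Q+0.35w_E+1.25w_\mu+0.76w_\nu,\\
(1+\nu_0)w_Q'&>1.67+0.35w_E+1.65w_\mu+2.03w_\nu,\\
\nu_0w_E'+1.84w_E&>0.79(1+w_Q)+1.31w_\mu+1.77(0.1+6.5\zeta),\\
w_\mu'&>0.75+1.96w_Q+2.7w_E+0.5w_\mu,\\
w_\nu'&>1.98+1.16w_Q+2.76w_E+2.25w_\mu+2.25w_\nu .
\end{aligned}
\end{equation}
To see this, note that $(1+\nu_0)w_Q'\ge1.872+21.3\zeta$. With this replacement the left hand sides are affine and the right hand sides are convex. It suffices to compare them at the end points:
\[
\begin{array}{c|ccccc}
\zeta=0&2.9>0.19&1.87>1.85&2.05>1.01&2>1.9&3.3>3.17\\
\zeta=0.18&2.9>2.38&5.7>5.46&4.75>4.23&4.88>4.51&9.78>9.21
\end{array}
\]

\begin{proposition}\label{decay}
There are $\theta,M,s_1>0$, depending only on $p_1$, such that for $s\ge s_1$ and $0\le\zeta\le0.18$
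\begin{equation}\label{est}
|\Delta Y|<Me^{-\theta s}w_Y(\zeta),\qquad Y\in\{P,Q,E,\mu,\nu\}.
\end{equation}
\end{proposition}

\begin{proof}
Choose $s_1$ by Lemma \ref{enter} and let $\theta\le\theta_0$. For large $M$, \eqref{est} holds at $s=s_1$. Suppose that equality occurs for a first value of $s$. By \eqref{strong}, at $\zeta=0$ we have
\[
|\Delta Q|\le0.022|\Delta P|,\qquad|\Delta E|\le0.392|\Delta P|,\qquad\Delta\mu=\Delta\nu=0,
\]
up to $O(e^{-\theta_0s})$. So for large $M$, equality at $\zeta=0$ is possible only for $Y=P$.

Let $L$ be the operator acting on $\Delta Y$ in \eqref{diff}. Its backward curve from the point of equality lies in the region where \eqref{est} holds non-strictly. Therefore at that point
\begin{equation}\label{touch}
L|\Delta Y|\ge L\big(Me^{-\theta s}w_Y\big).
\end{equation}
On the other hand $\mathcal B$ is convex, so the mean value theorem, \eqref{table} and \eqref{slopes} bound the right hand sides of \eqref{diff}. The diagonal entry of \eqref{table} applies to the variable for which equality holds. By the corresponding line of \eqref{weights} and $\nu\ge\nu_0$,
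\[
L|\Delta Y|\le Me^{-\theta s}(Lw_Y-\eta)
\]
with an absolute constant $\eta>0$. Since $\nu+\mu<3$ and $w_Y<2$, this contradicts \eqref{touch} if $6\theta<\eta$.
\end{proof}

By \eqref{strong} and \eqref{est}, on the shock $d\log U/ds=A+O(e^{-\theta s})$ and $W/U=\frac43+O(e^{-\theta s})$. Hence $WR^A$ converges to a positive limit. We have $c/W=\xi/(\nu+\mu)$ and $U=\mu c$. On the shock $\rho/\rho_a=4+O(e^{-\theta s})$. Together with \eqref{space} this gives the convergence of the profiles. We have proven the following theorem.

\begin{theorem}\label{main}
Let $p_1>p_0$, and let $\varepsilon$ be small depending on $p_1$. For all admissible data with $p(0,1)\ge p_1$ there is a unique solution with a single shock, of class $C^1$ in the wedge, up to a time $T$ at which the shock reaches the centre. The pressure behind the shock increases monotonically.

Let $A,\hat U,\hat c,\hat\rho$ be as in Proposition \ref{gud} and let $\rho_c=\rho_a(T,0)$. There is $W_c>0$ such that for $R\le1/C$
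\begin{equation}\label{conv}
\Big|\frac{WR^A}{W_c}-1\Big|+\Big\|\Big(\frac UW,\frac cW,\frac\rho{\rho_c}\Big)-(\hat U,\hat c,\hat\rho)\Big\|_{C^1(1\le\xi\le e^{0.18})}\le CR^\theta ,
\end{equation}
where $C,\theta>0$ depend only on $p_1$. In particular, as $t\to T$,
\[
R\sim\big((1+A)W_c(T-t)\big)^{1/(1+A)},\qquad p(t,R)\sim\tfrac34\rho_cW_c^2R^{-2A}.
\]
\end{theorem}

\section{Weak Shocks}

We now show that a weak shock with an arbitrary profile becomes admissible by itself.

\begin{theorem}\label{weak}
Let $K\ge1$. Let $\sigma>0$ be small depending on $K$, and let $\varepsilon$ be small depending on $K$ and $\sigma$. Consider compatible data on $1\le r\le3$ with $U(0,1)=\sigma$, at $C^1$ distance at most $K\sigma$ from the state of rest. Then the shock reaches the centre and \eqref{conv} holds, with $C,\theta$ depending only on $K$ and $\sigma$.
\end{theorem}

\begin{proof}
We shall fix a small $R_1$ depending only on $K$. Constants in $O(\cdot)$ may depend on $K$ and $R_1$. We take $\varepsilon$ smaller than a high power of $\sigma$, so that the errors due to the state ahead are negligible.

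Consider the region $R\le r\le3-2t$, while $R\ge R_1$. As long as $U,\ell,S,x,y,e$ are small, \eqref{first}, \eqref{second} and \eqref{bc} bound their growth linearly. By Gronwall's inequality they remain $O(\sigma)$. On the shock $1-n=O(\ell)$ and $U=\ell(1+O(\sigma))$. So \eqref{bc} gives $\dot\ell=\ell\,(1/R+O(\sigma))$, and on the shock
\begin{equation}\label{amp}
R\ell=\sigma(1+O(\sigma)),\qquad Rx-\ell=O(\sigma^2).
\end{equation}
Hence the solution exists until $R=R_1$.

From \eqref{second} we obtain
\[
D_+(rx-\ell)=O(\sigma^2),\qquad D_-(ry+\ell)=O(\sigma^2).
\]
Consider the part of the wedge with $R_1\le R\le2R_1$. The backward outgoing characteristics from it end on the shock, and the backward incoming characteristics end on $t=0$. Therefore
\[
rx-\ell=O(\sigma^2),\qquad|ry+\ell|\le C_0K\sigma+O(\sigma^2),
\]
with an absolute constant $C_0$. We also have
\[
2\partial_r(r\ell)=(ry+\ell)-(rx-\ell)+O(\sigma^2),\qquad \partial_r(r^2U)=\tfrac12r^2(x+y).
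\]
We integrate these from the shock, using \eqref{amp}. With relative errors at most $C_1KR_1+O(\sigma)$, where $C_1$ is absolute, we find
\[
r\ell\approx\sigma,\qquad r^2x\approx\sigma,\qquad r^2y\approx-\sigma,\qquad r^2U\approx\sigma R .
\]
Choosing first $R_1$ and then $\sigma$ small, we make $P$ and $Q$ as close as we wish to $1+\frac\xi2$ and $1-\frac\xi2$. Moreover $\mu$ is comparable to $\sigma$ and $\nu=\xi+O(\sigma)$.

Let now $R=R_1$. The backward outgoing characteristics and flow lines from the wedge reach the shock while $R\le2R_1$. There, by \eqref{bv}, $Q>\frac12$, and $E$ is positive and $O(\sigma^3)$. The latter property is preserved along the flow lines. Along the outgoing characteristics $L_+(Q+\frac34\delta)$ is close to
\[
-1-(1+\tfrac\xi2)\delta+\tfrac34\xi(1+\xi)=\tfrac12+\tfrac34\delta+\tfrac14\delta^2>0 .
\]
Hence $Q>\frac12-\frac34\delta$. All of \eqref{region} now holds. After a dilation of space and time by $1/R_1$, Theorem \ref{main} applies.
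\end{proof}

\section{Smooth Initial Data}

We pass from smooth data to the situation of Theorem \ref{weak}. The local picture is that of \cite{Leb,Yin,CL,BDSV}. We give a proof because we need estimates which are uniform in the amplitude and which last until the whole compression has been absorbed by the shock.

\subsection{Formation}
For $S=0$ the Riemann invariants $\alpha,\beta=3(c-1)\pm U$ satisfy $D_-\alpha=D_+\beta=2cU/r$. Let $\sigma$ be small and set
\[
t=\sigma\tau,\qquad r=1-\sigma\tau+\sigma^2X,\qquad c+U=1+\sigma\Lambda .
\]
As in \cite{CL} we use characteristic coordinates. Let $a$ be constant along incoming and $b$ along outgoing characteristics. Then
\begin{equation}\label{hod}
X_b=-\Lambda\tau_b,\qquad\tau_a=\frac{\sigma X_a}{1+c-U},\qquad\alpha_b=\frac{2\sigma cU}r\tau_b,\qquad\beta_a=\frac{2\sigma cU}r\tau_a .
\end{equation}
After cross differentiation this is a semilinear system for $\tau,X,\alpha/\sigma,\beta/\sigma$. It depends smoothly on $\sigma$, including $\sigma=0$.

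Fix a smooth odd function $\psi$ with $\psi'(0)=1$, $\psi'''(0)<0$, $\psi''<0$ on $(0,2)$, and $\psi=\frac12$ on $[2,\infty)$. Prescribe $\tau=b$, $\beta=0$ on $a=-3$, and $X=a$, $\alpha=\frac32\sigma(\frac12+\psi(a))$ on $b=0$. For $\sigma=0$ the solution has
\[
\tau=b,\qquad\Lambda=\tfrac12+\psi(a),\qquad X=a-b\Lambda .
\]
For small $\sigma$ the solution exists for $|a|\le3$, $|b|\le2$ and is close to this one in every $C^k$. It is the state of rest for $a\le-2$. From \eqref{hod}, $\beta_a,\beta_b=O(\sigma^3)$, and $\alpha_a=O(\sigma^3)$ for $a\ge2$. Hence $x=O(\sigma)$, and $y=O(\sigma)$ for $a\ge2$.

We restrict this solution to $t=0$. We extend it inward by the state of rest, and outward to $r=4$ smoothly, isentropically and with derivatives $O(\sigma)$. Let $\mathcal O_\sigma$ be a neighbourhood of these data among smooth, isentropic, spherically symmetric data, in the $C^5$ topology of the ball $r\le4$. We take it so small, depending on $\sigma$, that the bounds above persist, the solution of \eqref{hod} remains $C^3$ close to its limit, and $\varepsilon$ is as small as Theorem \ref{weak} requires. We work in $r\le4-2t$.

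We now use $(\tau,a)$ as coordinates and put $J=\partial_aX$. Below, $o(1)$ refers to $\sigma\to0$. The function $J$ first vanishes at a point within $o(1)$ of $(1,0)$, where it has a non-degenerate minimum in $a$. This is the first singularity. We move the origin of $(\tau,a)$ to this point, and pass to a uniformly moving frame in which $X=\Lambda=0$ there. The $C^3$ closeness gives, at $\tau=0$ and for $|a|\le2.9$,
\begin{equation}\label{cusp}
\begin{gathered}
X=(1+o(1))(a-\psi),\qquad J=(1+o(1))(1-\psi'),\\
\Lambda=(1+o(1))\psi,\qquad\partial_a\Lambda=\psi'+o(1).
\end{gathered}
\end{equation}

\subsection{Development}
Let $F_\tau(a)=a-(1+\tau)\psi(a)$, and let $a_\tau$ be its positive zero. For $0<\tau\le4$, $a_\tau$ is comparable to $\sqrt\tau$, and $a_4=\frac52$. By the concavity of $\psi$ and $\psi'''(0)<0$, there is $c_1>0$ such that
\begin{equation}\label{Fp}
F_\tau'(a)\ge c_1(\tau+a^2)\qquad\text{for }a_\tau-c_1\sqrt\tau\le|a|\le3 .
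\end{equation}

We approximate the solution by starting at a small time $\tau_0>0$. At this time we take the two outer branches of the solution of \eqref{hod} and cut them at $X=0$. The jump of $\alpha$ is of order $\sigma\sqrt{\tau_0}$. Since $\partial_a\beta=O(\sigma^3|J|)$, the jump of $\beta$ is $O(\sigma^3\tau_0^{3/2})$. The Hugoniot curve has second order contact with the curve $\beta=\mathrm{const}$, $S=0$. So a change of $\beta$ and $S$ behind the cut by $O(\sigma^3\tau_0^{3/2})$ produces the jump conditions. We make this change on an $r$-interval of length $\sigma\tau_0$, which alters $x,y,e$ by $O(\sigma^2)$. A further change on an arbitrarily short interval gives $x$ and $e$ their compatible values, which are $O(\sigma)$ by \eqref{reflect} below.

\begin{lemma}\label{dev}
For small $\sigma$ and all sufficiently small $\tau_0$, these data have a solution with a single shock on $\tau_0\le\tau\le4$. With $C$ independent of $\sigma$ and $\tau_0$,
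\[
|U|+|\ell|+|S|+|x|+|e|\le C\sigma,\qquad|y|\le C/(\sigma\tau).
\]
At $\tau=4$ we have $|y|\le C\sigma$, the jump of $U$ is $\frac34\sigma(1+o(1))$, and the state ahead is determined by the data in the region where the unperturbed data are at rest.
\end{lemma}

\begin{proof}
Let $X_s(\tau)$ be the position of the shock, and let $a_-<0<a_+$ be the labels of the characteristics which meet it. We assume, with $K$ large and $\vartheta$ small,
\begin{equation}\label{boot}
|U|+|\ell|+|S|+|x|+|e|\le K\sigma,\qquad|X_s|\le\vartheta\tau^{3/2},
\end{equation}
and we improve these bounds.

\emph{Incoming characteristics.} By \eqref{first}, $D_-(c+U)=O(\sigma)$. Also
\[
D_-J=-J\partial_r(c+U)=-J\big(\tfrac13(2y+x)+e-g\big).
\]
The term $y^2$ of \eqref{second} therefore cancels in the equation for $\mathcal Y=\frac23\sigma Jy$, and we get
\[
\partial_\tau\mathcal Y=O(\sigma)\mathcal Y+O(\sigma^3)J,\qquad\partial_\tau J=-\mathcal Y+O(\sigma^2)J .
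\]
At $\tau=0$ we have $\mathcal Y=\partial_a\Lambda+O(\sigma^2)J$. We integrate from \eqref{cusp}; the changes made at $\tau_0$ are absorbed in the error terms. For $|a|\le2.9$ this gives
\begin{equation}\label{burgers}
\begin{gathered}
\Lambda=(1+o(1))\psi+O(\sigma\tau),\qquad X=F_\tau+o(1)(|a|^3+\tau|a|+\tau^2),\\
J=F_\tau'+o(1)(a^2+\tau),\qquad\mathcal Y=\psi'+o(1).
\end{gathered}
\end{equation}
On characteristics with $|a|\ge2.1$ we have $y=O(\sigma)$ initially. By \eqref{second} this persists for the time $O(\sigma)$ under consideration.

\emph{The position of the shock.} By \eqref{burgers}, $F_\tau(a_\pm)=X_s+o(1)\tau^{3/2}$. For small $\vartheta$, \eqref{Fp} and continuity keep $a_\pm$ within $O(\vartheta\sqrt\tau)$ of $\pm a_\tau$. Therefore $J\ge\frac12c_1(\tau+a^2)$ on the characteristics with $|a|\le2.9$ which have not been absorbed. So $|y|\le C/(\sigma\tau)$, and the strength of the shock is comparable to $\sigma\sqrt\tau$.

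The speed of a weak shock is the mean of the characteristic speeds, up to the square of the strength. Thus
\[
X_s'=-\tfrac12\big(\psi(a_+)+\psi(a_-)\big)+o(1)\sqrt\tau .
\]
If $X_s=\vartheta\tau^{3/2}$, then $F_\tau(a_\pm)>0$, so $a_\pm>\pm a_\tau$ and $\psi(a_+)+\psi(a_-)\ge0$. Then $X_s'<\frac32\vartheta\sqrt\tau$, which rules out a first such time. The case $X_s=-\vartheta\tau^{3/2}$ is symmetric.

\emph{The reflected waves.} On both sides let $\beta$ denote the same function $3(e^{\ell/3}-1)-U$. The jumps of $\beta$ and $S$ are smooth functions of the state ahead and of the strength, and vanish to third order in the strength. On both sides $1-n=O(\sigma\sqrt\tau)$, so \eqref{kin} gives $\dot\ell,\dot U=O(\tau^{-1/2})$. We differentiate the jumps along the shock and use \eqref{kin} again. This yields
\begin{equation}\label{reflect}
|x|\le C(|x_a|+|U|+|U_a|)+O(\sigma^2),\qquad e=O(\sigma^2).
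\end{equation}

Along an outgoing characteristic $dt=\sigma^2J\,da/(2c)$, and along a flow line $dt=\sigma^2J\,da/c$. Since $\mathcal Y$ is bounded, $\int|y|\,dt\le C\sigma$ along these curves, with $C$ independent of $K$. The equations \eqref{second} for $x$ and $e$ are affine in $y$. The quantities $U,\ell$ change by $O(\sigma^2)$ along incoming characteristics, and $S=O(\sigma^3)$. Integrating, and using \eqref{reflect} at the shock, we obtain the first bound of \eqref{boot} with a constant independent of $K$. The same integration applies before the first singularity. This closes the argument.

At $\tau=4$ we have $a_\pm=\pm\frac52+O(\vartheta)$. All characteristics with $|a|\le2.1$ have been absorbed, which gives the last statements.
\end{proof}

At $\tau=4$ the hypotheses of Theorem \ref{weak} hold after a dilation close to the identity, uniformly in $\tau_0$. So each approximate solution continues to the centre and satisfies \eqref{conv} with uniform constants.

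Away from the first singularity and from the collapse, these solutions are uniformly Lipschitz on each side of their shocks. The shock curves have uniformly Lipschitz speeds there. As $\tau_0\to0$ their data converge uniformly to the state at $\tau=0$. A subsequence therefore converges to a weak solution with a single shock, across which the entropy increases, and the estimates pass to the limit. We have proven the following theorem.

\begin{theorem}\label{smooth}
For every sufficiently small $\sigma>0$ there is a non-empty $C^5$-open set $\mathcal O_\sigma$ of smooth, isentropic, spherically symmetric data with the following properties.
\begin{enumerate}
\item The data differ from the state of rest by $O(\sigma)$ in supremum norm and in radial total variation.
\item The solution is smooth up to a time of order $\sigma$, at which a shock forms. It continues, in a domain of determinacy containing the shock, as an entropy solution which is locally Lipschitz on each side of the shock away from its point of formation.
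\item The shock reaches the centre in finite time, and the flow behind it converges to Guderley's solution. The estimate \eqref{conv} holds with the Lipschitz norm in place of the $C^1$ norm. In particular, the pressure behind the shock is asymptotic to a positive multiple of $R^{-2A}$.
\end{enumerate}
\end{theorem}

\end{document}
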